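\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\best}{\mathrm{top}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\unc}{\mathrm{unc}}
\newcommand{\fail}{\mathrm{fail}}
\newcommand{\miss}{\mathrm{miss}}
\newcommand{\loss}{\mathrm{loss}}

\begin{document}
\title{Hardness of Approximating Optimal Multi-Item Auctions\\ with Independent Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that revenue maximization with independent item values has no polynomial-time approximation scheme, even when welfare maximization is easy. Our instances have one additive bidder, at most two possible values per item, and a downward-closed feasibility constraint over which a dynamic program maximizes any linear function. Unless NP has subexponential-time algorithms, for every small constant $\eps$ the optimal revenue from $m$ items cannot be approximated within $1\pm\eps$ in time $2^{(\log m)^{(1/\eps)^{1/16}}}$. The reduction from revenue to welfare of Cai, Daskalakis and Weinberg, which is polynomial in the number of types, therefore cannot be made polynomial in the description of a product prior. It cannot even be made quasi-polynomial with a power of $\log m$ that is independent of $\eps$.

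We also show that approximation within some constant is NP-hard for an unconstrained additive bidder whose values are local functions of independent bits, and takes exponentially many queries for a submodular bidder with independent items.
\end{abstract}

\section{Introduction}\label{sec:intro}

Consider a seller who has $m$ items, faces additive bidders drawn from known distributions, and wants to maximize expected revenue. If each distribution is given as a list of types, her problem is tractable. Cai, Daskalakis and Weinberg~\cite{CDW12a} used a constructive version of Border's theorem~\cite{Border91} to compute an optimal auction in polynomial time (see also~\cite{AFHHM12}). They then allowed an arbitrary constraint $\cF$ on the allocation and showed that revenue reduces to welfare~\cite{CDW12b}. Given an algorithm that maximizes linear functions over $\cF$, one can come within any additive error of the optimal revenue, in time polynomial in the number of types and the inverse of the error.

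The prior studied most often, however, is a product over the items. If each item has two possible values, then $O(m)$ numbers describe the prior, but there are $2^m$ types and these algorithms take exponential time. This leaves a basic question: \emph{does near-optimal revenue maximization reduce to welfare maximization in time polynomial in the description of a product prior?}

There have been reasons to expect so. For independent items, polynomially many samples determine a near-optimal auction~\cite{GW21}. A constant fraction of the optimum can be found in polynomial time, whatever downward-closed constraint each bidder has~\cite{COZ22}. For one unit-demand bidder there is a quasi-polynomial time approximation scheme~\cite{KMSSW19}. The hardness results of~\cite{DDT14,CDOPSY15} concern only exact optimization. Our main result is that the answer is nevertheless no.

We write $\OPT$ for the best revenue of a randomized, incentive compatible and individually rational mechanism, and $\mathrm{SUBEXP}=\bigcap_{\gamma>0}\mathrm{DTIME}(2^{n^\gamma})$. The assumption $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$ is implied by the Exponential Time Hypothesis.

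\begin{theorem}\label{thm:main}
Assume $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. For every sufficiently small constant $\eps>0$, no algorithm running in time
\[
2^{(\log m)^{(1/\eps)^{1/16}}}
\]
approximates $\OPT$ within a factor $1\pm\eps$. This holds for one additive bidder whose $m$ values are independent, each with support of size at most two, and for downward-closed constraints $\cF$ over which any linear function can be maximized in time $\mathrm{poly}(m)$.
\end{theorem}

The theorem rules out a PTAS, and also a running time of $m^{f(\eps)(\log m)^c}$ for any function $f$ and constant $c$. The power of $\log m$ must grow polynomially in $1/\eps$. This is the form of the running time in~\cite{KMSSW19}, so no scheme for general constraints can improve on that form. Since there is one bidder, the theorem applies equally to Bayesian and dominant-strategy auctions. It extends to algorithms that output a mechanism instead of a number, even if the mechanism is only approximately truthful (Corollary~\ref{cor:mech}).

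The obstacle to proving such a result is concentration. To encode a graph with $N$ vertices, one wants two kinds of bidders who differ on about $N$ small values, so that the graph determines how well one kind can imitate the other. Under a product prior, almost all types look alike on any fixed large set of comparable items.

But a bidder can choose where to look. Among $2^{O(K)}$ independent copies of a gadget with $K$ parts, there is usually one in which every part is unusually valuable. If the seller must offer all the copies, because other types need them, an imitator will pick that one. This gives about $\log m$ unusual values. Our main idea is to nest the choice: each of the $K$ valuable parts leads the imitator to a fresh collection of copies, among which she chooses again. After $r+1$ rounds she has found about $(\log m)^{r+1}$ unusual values, and the revenue gap has shrunk only polynomially in $r$.

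\subsection{Beyond Independent Additive Values}

Two simpler results show what happens if we relax independence or additivity. The first is in the setting of~\cite{CDW12a}, with no feasibility constraint, but with a prior given by a very simple Bayesian network.

\begin{theorem}\label{thm:local}
For some constant $\eps_0>0$, it is NP-hard to approximate $\OPT$ within $1\pm\eps_0$ for one unconstrained additive bidder, when the prior is generated by independent fair bits and each value is an explicitly given function of $O(1)$ of them.
\end{theorem}

Kothari et al.~\cite[Open Questions 1 and 2]{KMSSW19} ask, among other things, for a subexponential-time approximation scheme for bidders who are subadditive over independent items. With value and demand queries there is none.

\begin{theorem}\label{thm:submod}
For one bidder who is monotone submodular over independent items, no mechanism making $2^{o(m)}$ value and demand queries guarantees more than $(12/13+o(1))\OPT$.
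\end{theorem}

\subsection{Related Work}

\paragraph{Computing Optimal Auctions.} The algorithms of~\cite{CDW12a,AFHHM12,CDW12b} are polynomial in the number of types. For independent items, constant-factor approximations are known for unit-demand~\cite{CHK07}, additive~\cite{BILW14} and subadditive~\cite{RW15} bidders. Cai, Oikonomou and Zhao~\cite{COZ22} compute one for many constrained-additive or XOS bidders. The closest work on approximation schemes is~\cite{KMSSW19}, whose scheme for one unit-demand bidder takes time $2^{(\log m)^{\mathrm{poly}(1/\eps)}}$. Priors given by graphical models are studied from the viewpoint of learning in~\cite{BCD20}.

\paragraph{Hardness Results.} With independent values, exact optimization is intractable for an additive~\cite{DDT14} or unit-demand~\cite{CDOPSY15} bidder, and even for i.i.d.\ items~\cite{LLW26}. Gopalan, Nisan and Roughgarden~\cite{GNR15} give complexity barriers to exact analogues of Border's theorem. None of these results excludes an approximation scheme. Hardness of approximation is known for lists of arbitrarily correlated combinatorial valuations~\cite{CDW13,CW20}. Dughmi, Han and Nisan~\cite{DHN14} prove exponential sample lower bounds for correlated priors. We know of no earlier published hardness of approximation for randomized mechanisms with independent additive values and an easy welfare problem.

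\paragraph{Techniques.} That a seller can extract the surplus from many small independent values is a classical observation~\cite{Armstrong99,JS07}, and it is what our construction must get around. Making the distance from a \emph{random} target to a set depend on an NP witness is similar in spirit to the covering radius reductions of~\cite{GMR05}. Quasi-polynomial lower bounds for approximation are usually proved by birthday repetition~\cite{AIM14}, which we do not use. The proof of Theorem~\ref{thm:submod} adapts the hidden-set functions of~\cite{SF11}, following the use of such functions for revenue in~\cite{CDW13}.

\subsection{Roadmap of Remaining Sections}
Section~\ref{sec:prelim} fixes notation and the graph problem that we reduce from. Section~\ref{sec:warmup} proves Theorem~\ref{thm:local} and introduces the gadget used in Section~\ref{sec:main}, which proves Theorem~\ref{thm:main}. Section~\ref{sec:submod} proves Theorem~\ref{thm:submod}. Two routine proofs are in Appendix~\ref{app}.

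\section{Preliminaries and notation}\label{sec:prelim}

There is one bidder. Her \emph{type} is a vector $t\in\mathbb{R}_{\ge0}^m$, and her value for a set $T$ of items is $t(T)=\sum_{j\in T}t_j$. The seller may allocate any set in a downward-closed family $\cF$.\footnote{Equivalently, the seller is unconstrained and the bidder is constrained-additive, valuing a set at its best subset in $\cF$. Replacing each allocation by the reported type's best feasible subset preserves revenue and truthfulness.} A \emph{mechanism} gives each type $t$ a random set $T_t\in\cF$ and charges an expected payment $\pi(t)$. The utility of $t$ is $u(t)=\E[t(T_t)]-\pi(t)$, so the revenue is $\E[t(T_t)-u(t)]$.

Individual rationality (IR) means that $u(t)\ge0$ for all $t$. Incentive compatibility (IC) means that $u(t')\ge\E[t'(T_t)]-\pi(t)$ for all types $t,t'$. Together they imply
\begin{equation}\label{eq:ic}
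u(t')\ \ge\ \E\big[t'(T_t)-t(T_t)\big].
\end{equation}
A \emph{menu} is a list of priced lotteries that includes the empty set at price zero. It defines an IC and IR mechanism in which each type takes a favorite entry. We break ties toward the higher price.

We write $\alpha(G)$ for the size of a largest independent set of a graph $G$, and $\log$ for $\log_2$. We use one outside result, a standard consequence of the PCP theorem.

\begin{theorem}[\cite{AS98,ALMSS98,PY91}]\label{thm:pcp}
There are constants $D$ and $\delta_0>0$ such that, given an integer $k$ and a graph $G_0$ with $n$ vertices and maximum degree at most $D$, it is NP-hard to distinguish $\alpha(G_0)\ge k$ from $\alpha(G_0)\le k-\delta_0n$.
\end{theorem}

Put $s=D+1$, and fix a constant $0<\delta\le\delta_0/2$ with $1/\delta$ an integer. The following convenient form is derived in Appendix~\ref{app}.

\begin{lemma}\label{lem:graph}
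Fix an integer $r\ge0$. An instance of Theorem~\ref{thm:pcp} with $n$ large can be converted in polynomial time into a number $a\in[\delta,1]$ and a graph $G$ of maximum degree at most $D$ on a vertex set $V=[K]^{r+1}$ of size $N=\Theta(n)$. The set $V$ is partitioned into $s$ independent sets $V_1,\dots,V_s$ of equal size, called \emph{sides}. The two cases become:
\begin{itemize}
\item \emph{(yes-graph)} some independent set $I$ contains at least an $a$ fraction of every side;
\item \emph{(no-graph)} $\alpha(G)\le(a-\delta)N$.
\end{itemize}
\end{lemma}

A large independent set will help an imitator. Yes-graphs will therefore give \emph{low} revenue, and no-graphs high revenue.

\section{Warm-Up: Locally Correlated Values}\label{sec:warmup}

Regard each edge of $G$ as a \emph{channel} shared by its two endpoints, and add private channels so that every vertex has exactly $D$. Each channel holds $p$ bits. A \emph{setting} $\omega$ assigns values to all channel bits. Vertex $v$ reads its own channels, in a fixed order, and obtains a string $\omega_v\in\Sigma=\{0,1\}^{pD}$. A \emph{target} is an arbitrary vector $R\in\Sigma^V$, and $\omega$ \emph{hits} $R$ at $v$ if $\omega_v=R_v$.

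\begin{example}
Let $D=1$, let $G$ have two vertices, and let $R$ be uniformly random. If there is no edge, some setting hits both vertices. If there is an edge, both vertices read the same string, so with probability $1-2^{-p}$ only one can be hit.
\end{example}

In general, the number of vertices at which a random target can be hit is about $\alpha(G)$. The next two lemmas give the two directions. In the first, it matters that the setting is uniformly distributed, since the seller then cannot afford to turn it away.

\begin{lemma}\label{lem:hit}
Let $I$ be an independent set and $R$ a uniformly random target. Copy the channels of each $v\in I$ from $R_v$, and fill all other channels with fresh uniform bits. The resulting setting is uniformly distributed and hits $R$ on all of $I$.
\end{lemma}
\begin{proof}
No channel belongs to two vertices of $I$, so each bit of the setting is a different uniform bit.
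\end{proof}

\begin{lemma}\label{lem:nohit}
Let $G$ be a no-graph. Let $Z\subseteq V\times\Sigma$ be a random set that contains any $k$ given pairs with distinct vertices with probability at most $|\Sigma|^{-k}$, for every $k$. Then, except with probability $2^{N-p\delta N/2}$, every setting $\omega$ has $(v,\omega_v)\in Z$ for fewer than $(a-\delta/2)N$ vertices $v$.
\end{lemma}
\begin{proof}
Let $U\subseteq V$ have size at least $(a-\delta/2)N$ and contain $e$ edges. Deleting one endpoint of each edge leaves an independent set, so $e\ge\delta N/2$. The vertices of $U$ have $D|U|-e$ channels between them, which can be set in $|\Sigma|^{|U|}2^{-pe}$ ways. Each way puts all the pairs $(v,\omega_v)$, $v\in U$, in $Z$ with probability at most $|\Sigma|^{-|U|}$. Sum over these ways and over the at most $2^N$ sets $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Use Lemma~\ref{lem:graph} with $r=0$. Let $p=4/\delta$ and $B=1/(a-\delta/2)$, so that $1<B\le2/\delta$. The items are the pairs in $V\times\Sigma$. A fair bit decides whether the bidder is low or high. A \emph{low} bidder has a uniform setting $\omega$ and values each item $(v,\omega_v)$ at $1/N$. A \emph{high} bidder has a uniform target $R$ and values each item $(v,R_v)$ at $B/N$. All other values are zero. Each value depends on at most $2pD+1$ bits, and the expected value of all the items is $(1+B)/2$.

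Suppose $G$ is a no-graph. Offer each set $\{(v,\omega_v):v\in V\}$ at price $1$, and the set of all items at price $B$. Low types pay $1$. By Lemma~\ref{lem:nohit}, with probability at least $1-2^{-N}$ a high type values every set of the first kind below $1$, and so pays $B$. Hence $\OPT\ge(1+B)/2-o(1)$.

Suppose $G$ is a yes-graph, and fix any mechanism. Let $1-d$ be the expected value that a low type receives. Thus $d$ is the expected fraction of her items $(v,\omega_v)$ that are withheld. Couple a high type $t'$ with a low type $t$ by Lemma~\ref{lem:hit}. Then $\E[t'(T_t)]\ge B(a-d)$, and~\eqref{eq:ic} gives $\E[u(t')]\ge B(a-d)-1=B(\delta/2-d)$. The revenue is therefore at most
\[
\frac{1+B}{2}-\frac12\Big(d+\max\{0,\,B(\delta/2-d)\}\Big)\ \le\ \frac{1+B}{2}-\frac\delta4 .
\]
Since $B\le2/\delta$, the two cases differ by a constant factor.
\end{proof}

\section{Independent Values}\label{sec:main}

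The warm-up used correlation in two places. We replace them as follows.
\begin{enumerate}
\item The items wanted by a low type were tied together by the channels. Now the channel bits will be independent items, and the feasibility constraint will tie them to the items $(v,\sigma)$, which we call \emph{features}. A feasible set contains features from only one side. This keeps welfare maximization easy.
\item Low and high types differed on $N$ values. Now the features will sit at the leaves of a tree of copies. The counterpart of a low type is led through the tree by valuable items called \emph{keys}, and reaches ordinary leaves. The counterpart of a high type is led by valuable items called \emph{markers}. A marker leaves her a choice among many copies, which she uses to find more markers, and in the end to find a valuable feature for almost every vertex.
\end{enumerate}

\subsection{The Instance}

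Fix a large integer $r$ and take $G$ from Lemma~\ref{lem:graph}. The term $o(1)$ always refers to $K\to\infty$ with $r$ fixed. The parameters that determine values are
\[
B=\frac{20r}{\delta},\qquad H=sB+3r,\qquad \Delta=H+1,\qquad \Lambda=10r\Delta,\qquad \Delta_0=2\Lambda-B\Big(a-\frac\delta4\Big).
\]
Note that $\Lambda\le\Delta_0\le2\Lambda$. The remaining parameters are
\begin{gather*}
\mu=r^{-9},\qquad \lambda=\frac1{2r\Lambda},\qquad J=\Big\lceil\frac{\ln(1/\mu)}{\lambda}\Big\rceil,\qquad p=\Big\lceil\frac{16\log(2/\mu)+4}{\delta}\Big\rceil,\\
C=\Lambda(J+2pD+5),\qquad q=\frac1{80\Lambda C},\qquad \beta=\frac1{pDN},\qquad A=K(2/\mu)^K .
\end{gather*}
We have $\Lambda=\Theta(r^2)$ and $C=\Theta(r^5\log r)$. So for large $r$,
\begin{equation}\label{eq:params}
\mu\le\lambda,\qquad \mu H\le1,\qquad \mu J\lambda\le1,\qquad (2r+1)\Lambda\mu\le\frac1{10C},\qquad \frac q{4C}\ge20\Lambda r^{-15}.
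\end{equation}

\paragraph{The Items.} Most items belong to a tree of \emph{units}, with levels $0,\dots,r+1$. A unit $X$ at level $\ell$ has an \emph{address} in $[K]^\ell$ and a \emph{weight} $w_X=K^{-\ell}$. Many units share an address. The one unit at level $0$ is the \emph{root}, units at levels $1,\dots,r$ are \emph{internal}, and units at level $r+1$ are \emph{leaves}.
\begin{itemize}
\item The address of a leaf is a vertex of $G$. A leaf contains one \emph{feature} item for each $\sigma\in\Sigma$.
\item Every other unit consists of $A$ \emph{groups}. A group has one \emph{marker} item and $A$ \emph{cells}. We also call it the marker of each of these cells.
\item A cell has $J$ \emph{key} items, or just one if the cell is in the root. It also has $K$ \emph{children}. These are units at the next level, whose addresses extend the address of the cell's unit by $1,\dots,K$.
\end{itemize}
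Outside the tree there is one \emph{filler} item, and a \emph{zero-item} and a \emph{one-item} for every channel bit.

\paragraph{The Values.} Independently of all the others, each item is either \emph{hot} or \emph{cold}. Its value is its base value, plus a bonus if it is hot.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c|c}
item & base value & bonus & probability of being hot\\\hline
filler & $\Lambda$ & & $0$\\
root marker & $1$ & $\Delta_0$ & $q/A$\\
root key & $0$ & $2\Lambda$ & $q/A^2$\\
marker in an internal unit $X$ & $w_X$ & $\Delta w_X$ & $\mu/A$\\
$j$-th key of a cell of an internal unit $X$ & $0$ & $(H+j/J)w_X$ & $\lambda/A^2$\\
feature & $s/N$ & $sB/N$ & $\mu/|\Sigma|$\\
zero-item & $\beta$ & & $0$\\
one-item & $0$ & $2\beta$ & $1/2$
\end{tabular}
\end{center}

\paragraph{The Constraint.} A \emph{route} $\rho$ picks a cell of the root, then a cell in each child of that cell, and so on down to the leaves. It visits exactly one unit with each address, so the units it visits at each level have total weight $1$. Given a route $\rho$, a setting $\omega$ and a side $i$, a \emph{$(\rho,\omega,i)$-bundle} consists of:
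\begin{itemize}
\item the marker and any one key of each cell picked by $\rho$;
\item for each channel bit, the zero-item or the one-item, as specified by $\omega$;
\item for each $v\in V_i$, the feature $\omega_v$ in the leaf of $\rho$ with address $v$.
\end{itemize}
The family $\cF$ consists of all subsets of bundles, and all subsets of pairs formed by the filler and a root marker.

\begin{lemma}\label{lem:dp}
For fixed $r$ we have $\log m=\Theta(K)$, and the instance can be built in time $\mathrm{poly}(m)$. Any linear function can be maximized over $\cF$ in time $\mathrm{poly}(m)$.
\end{lemma}
The proof is in Appendix~\ref{app}.

\subsection{The Value of a Bundle}

Fix a type $t$. Let $\omega(t)$ be the setting whose ones are the bits with a hot one-item. Let $\ch(t)\le2$ be the value of the channel items specified by $\omega(t)$. The channel items of any setting $\omega$ are then worth $\ch(t)-\beta\,d(\omega,\omega(t))$, where $d$ is Hamming distance.

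For a cell $c$ of an internal unit $X$, let $\key(c)$ be the largest value of a key of $c$, divided by $w_X$. Let
\[
b(c)=\Delta\cdot\one[\text{the marker of $c$ is hot}]+\key(c).
\]
Write $\rho(X)$ for the cell that $\rho$ picks in $X$. The markers and features of a bundle have total base value $r+2$. So, with the best choice of keys, a $(\rho,\omega,i)$-bundle is worth
\begin{equation}\label{eq:value}
(\text{root bonuses})+r+2+\sum_X w_X\,b(\rho(X))+\frac{sB}{N}\,f+\ch(t)-\beta\,d(\omega,\omega(t)),
\end{equation}
where $X$ ranges over the internal units visited by $\rho$, and $f$ is the number of hot features in the bundle. Apart from the root bonuses, this is at most $r+4+2r\Delta+B\le\Lambda$. In particular, no feasible set is ever worth more than $5\Lambda$.

Let $\best(X)$ be the largest $\key(c)$ over the cells of an internal unit $X$, and let $\kappa=\E[\best(X)]$. Call $X$ \emph{clean} if $\best(X)$ is positive and is attained by exactly one cell, its \emph{best} cell. The probability that $X$ has no hot key is at most $e^{-J\lambda}\le\mu$. Given the largest index $j$ of a hot key and the first cell whose $j$-th key is hot, a later such cell exists with probability at most $\lambda$. By~\eqref{eq:params},
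\begin{equation}\label{eq:kappa}
\Pr[X\text{ is not clean}]\le2\lambda,\qquad \Delta-2\le\kappa\le\Delta .
\end{equation}

Call $X$ \emph{crowded} if one of its groups contains both a hot marker and a hot key. If $X$ is not crowded, then $b(c)\le\Delta$ for all its cells. In any case $b(c)\le2\Delta$.

\begin{lemma}\label{lem:crowd}
With probability $1-o(1)$, every cell has fewer than $8(r+1)$ crowded children.
\end{lemma}
\begin{proof}
A unit is crowded with probability at most $A\cdot\frac\mu A\cdot\frac{AJ\lambda}{A^2}\le\frac1A$, independently of the other units. For large $K$ we have $K\le\sqrt A$. A given cell then violates the claim with probability at most $(K/A)^{8(r+1)}\le A^{-4(r+1)}$, and there are at most $A^{3(r+1)}$ cells.
\end{proof}

On this event, however a route continues below any given cell, crowded units make up an $o(1)$ fraction of its weight at each lower level.

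We next show that, starting from a typical cell, following the best keys is nearly optimal, and that departures from them are costly. One recursion gives both facts, if we add a small reward for departing. For a leaf $X$, let $M(X)=sB$ if $X$ has a hot feature and $M(X)=0$ otherwise. For an internal unit $X$, let
\begin{equation}\label{eq:M}
M(X)=\max_{c}\Big\{b(c)+\tfrac1J\,\one[X\text{ is clean and $c$ is not its best cell}]+\overline M(c)\Big\},
\end{equation}
where $c$ ranges over the cells of $X$ and $\overline M(c)$ is the average of $M$ over the children of $c$. Always $0\le M(X)\le r(2\Delta+1)+sB\le\Lambda$.

Let $\dev(\rho)$ be the total weight of the clean units visited by $\rho$ in which it does not pick the best cell. Unrolling~\eqref{eq:M} shows that every bundle whose route $\rho$ starts at the root cell $c_0$ satisfies
\begin{equation}\label{eq:unroll}
\sum_X w_X\,b(\rho(X))+\frac{sB}N\,f+\frac{\dev(\rho)}J\ \le\ \overline M(c_0).
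\end{equation}

\begin{lemma}\label{lem:M}
A unit $X$ at level $r+1-h$, where $0\le h\le r$, has
$\E[M(X)]\le h\kappa+(2h+1)\Lambda\mu+o(1)$.
\end{lemma}
\begin{proof}
For $h=0$ we have $\E[M(X)]\le sB\mu\le\Lambda\mu$. Let $h\ge1$, and put $y=(h-1)\kappa+(2h-1)\Lambda\mu$. With probability at least $1-2\mu-o(1)$, all of the following hold:
\begin{enumerate}
\item[(i)] $X$ has no hot marker and has at least one hot key;
\item[(ii)] every cell $c$ of $X$ with $\key(c)>0$ has $\overline M(c)\le y+o(1)$;
\item[(iii)] the event of Lemma~\ref{lem:crowd} occurs.
\end{enumerate}
To see (ii), note that $\overline M(c)$ is an average of $K$ independent variables in $[0,\Lambda]$, each with mean at most $y+o(1)$ by induction. It exceeds its mean by $K^{-1/3}$ with probability $o(1)$. It is independent of the keys of $X$, and the expected number of cells with a hot key is at most the constant $J\lambda$.

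Assume (i)--(iii), and consider the term of a cell $c$ in~\eqref{eq:M}. Suppose first that $\key(c)>0$. The reward $1/J$ is given only when $\key(c)\le\best(X)-1/J$, so the term is at most $\best(X)+y+o(1)$.

Suppose instead that $\key(c)=0$, so that $b(c)=0$. By (iii), $\overline M(c)\le(h-1)(\Delta+1)+sB+o(1)$. Since $\Delta+1\le\kappa+3$ by~\eqref{eq:kappa}, the term is at most
\[
1+3(h-1)+sB+(h-1)\kappa+o(1)\ \le\ H+(h-1)\kappa\ \le\ \best(X)+y .
\]
So $M(X)\le\best(X)+y+o(1)$ when (i)--(iii) hold, and $M(X)\le\Lambda$ otherwise. Taking expectations completes the induction.
\end{proof}

\paragraph{The Benchmark.} Call a type \emph{plain} if no marker or key of the root is hot. Call it \emph{keyed} if exactly one is hot and that one is a key, and \emph{marked} if exactly one is hot and that one is a marker. The keyed and marked classes each have probability between $q/2$ and $q$. Types in none of the three classes have total probability at most $2q^2$. Conditioning on a class does not affect any item outside the root's markers and keys.

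The \emph{canonical route} $\rho^*$ of a keyed type starts at the cell of her hot root key. In each internal unit $X$ that it visits, it picks a uniformly random cell among those attaining $\best(X)$. Whether it visits $X$ depends only on keys at higher levels. Define
\begin{align*}
P&=2\Lambda+r+2+r\kappa+\E[\ch(t)],\\
W&=\Pr[\text{plain}]\,(\Lambda+1)+\Pr[\text{marked}]\,(\Lambda+1+\Delta_0)+\Pr[\text{keyed}]\,P .
\end{align*}
Here $\Lambda+1$ and $\Lambda+1+\Delta_0$ are the largest values of a feasible set to a plain and to a marked type, by the bound following~\eqref{eq:value}. The number $P$ is essentially what a keyed type gets from her canonical route. We have $\Lambda/2\le W\le5\Lambda$, and $W$ can be computed exactly in time $\mathrm{poly}(m)$.

\subsection{No-Graphs: The Seller Earns the Benchmark}

\begin{proposition}\label{prop:no}
If $G$ is a no-graph, then $\OPT\ge W-o(1)$.
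\end{proposition}
\begin{proof}
Offer the following menu.
\begin{enumerate}
\item[(a)] The filler and the first root marker, at price $\Lambda+1$.
\item[(b)] The filler and any one root marker, at price $\Lambda+1+\Delta_0$.
\item[(c)] For any route $\rho$, choice of keys and setting $\omega$, the $(\rho,\omega,i)$-bundle with a uniformly random side $i$, at price $P-K^{-1/3}$.
\end{enumerate}

A plain type values every entry of (c) at no more than $\Lambda$, so she takes (a).

A keyed type gets utility zero from (a) and negative utility from (b). With her canonical route, the best keys and the setting $\omega(t)$, an entry of (c) is worth at least
\[
2\Lambda+r+2+\sum_Xw_X\,\best(X)+\ch(t).
\]
This has mean $P$. Its variance is $o(K^{-2/3})$, because each level contributes an average of at least $K$ independent bounded terms, and so do the channels. By Chebyshev's inequality she takes an entry of (c) with probability $1-o(1)$.

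For marked types, we first bound the number of hot features. A route makes at most $2N/K$ choices, each among $A^2$ cells, and $\log A\le2K\log(2/\mu)$. So there are at most $2^{8N\log(2/\mu)}$ routes. For a fixed route, the hot features in its leaves form a set $Z$ satisfying the hypothesis of Lemma~\ref{lem:nohit}. Since $p\delta/2\ge8\log(2/\mu)+2$, a union bound shows that, except with probability $2^{-N}$, every route and every setting specify fewer than $(a-\delta/2)N$ hot features over all sides together.

Assume this event and that of Lemma~\ref{lem:crowd}. Each side is chosen with probability $1/s$. So by~\eqref{eq:value}, a marked type values every entry of (c) at no more than
\[
\Delta_0+r+2+r\Delta+B(a-\delta/2)+2+o(1)\ =\ 2\Lambda+r+4+r\Delta-5r+o(1).
\]
By~\eqref{eq:kappa} this is at most $P+2-3r+o(1)$, which is below the price. Her hot marker is the first one only with probability $1/A$. So with probability $1-o(1)$ she takes (b).

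The remaining types pay nonnegative amounts.
\end{proof}

\subsection{Yes-Graphs: Marked Types Imitate Keyed Types}

Let $G$ be a yes-graph with independent set $I$. We first describe how a marked type $t'$ selects a route $\rho'$ and a target $R$. Call a cell \emph{lucky} for $t'$ if each of its $K$ children has a hot marker or, if the children are leaves, a hot feature. Starting from the root, she proceeds as follows.
\begin{itemize}
\item In a unit that is not a leaf, she selects a uniformly random hot marker. She then picks a uniformly random lucky cell in its group.
\item In the leaf with address $v$, she selects a uniformly random hot feature. Its index is $R_v$.
\end{itemize}
If there is no hot marker, lucky cell or hot feature to choose, she chooses uniformly among all the markers of the unit, cells of the group, or features of the leaf. Let $\fail$ be the total weight of the visited units in which the selected marker or feature is cold.

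\begin{lemma}\label{lem:couple}
We have $\E[\fail]=o(1)$. Moreover, the selection can be coupled with a keyed type $t$ and her canonical route $\rho^*$ so that $t'$ and $(t,\rho^*)$ have their correct distributions, $\rho^*=\rho'$, and $\omega(t)$ hits $R$ on all of $I$.
\end{lemma}
\begin{proof}
A unit other than the root has a hot marker or feature with probability at least $1-e^{-\mu}\ge\mu/2$. So the cells of a group are independently lucky with probability at least $(\mu/2)^K=K/A$, and a group has no lucky cell with probability at most $e^{-K}$. The event that a given group is selected depends only on markers at its own level and above. The luck of its cells depends only on the next level. A visited unit can fail only if the group selected just above it had no lucky cell. Hence $\E[\fail]\le(r+1)e^{-K}$.

Consider the permutations of the items generated by permuting the groups of a unit, the cells of a group, or the features of a leaf, where groups and cells carry everything below them along. These permutations preserve the distribution of a marked type and commute with her selection rule. They act transitively on pairs consisting of a route and a target. So $(\rho',R)$ is uniformly distributed. By the same symmetry, $\rho^*$ is a uniform route. The setting $\omega(t)$ is uniform and independent of $\rho^*$, since it depends only on channel items.

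Now draw $(t',\rho',R)$, and build $\omega$ from $R$ as in Lemma~\ref{lem:hit}. The pair $(\rho',\omega)$ is uniform, so it has the same distribution as $(\rho^*,\omega(t))$. Draw $(t,\rho^*)$ from its conditional distribution given $\rho^*=\rho'$ and $\omega(t)=\omega$.
\end{proof}

Work under this coupling. Let $c_0$ be the cell of the hot root key of $t$, and define
\[
U(t)=2\Lambda+r+2+\ch(t)+\overline M(c_0),\qquad \loss(T)=U(t)-t(T).
\]
By Lemma~\ref{lem:M} and~\eqref{eq:params}, for large $K$,
\begin{equation}\label{eq:U}
\E[U(t)]\le P+\frac1{8C}.
\end{equation}
Let $\unc$ be the total weight of the internal units on $\rho^*$ that are not clean. By~\eqref{eq:kappa}, $\E[\unc]\le2r\lambda=1/\Lambda$. Finally, let
\begin{equation}\label{eq:Y}
Y=\Delta_0+r+2+r\Delta+Ba=2\Lambda+r+2+r\Delta+5r\ \ge\ P+5r-2 .
\end{equation}
The next lemma says that any set that is nearly efficient for $t$ is worth nearly $Y$ to $t'$.

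\begin{lemma}\label{lem:transfer}
Every $T\in\cF$ satisfies $\loss(T)\ge0$ and
\[
t'(T)\ \ge\ Y-C\cdot\loss(T)-\Lambda(\unc+\fail).
\]
\end{lemma}
\begin{proof}
If $T$ does not contain the hot root key of $t$, then $t(T)\le\Lambda+1$, so $\loss(T)\ge1$. The claim follows because $Y\le5\Lambda\le C$.

Otherwise $T$ is contained in a $(\rho,\omega,i)$-bundle $\overline T$ whose route starts at $c_0$. Write $d=d(\omega,\omega(t))$ and $\dev=\dev(\rho)$. Let $\miss$ be the total base value of the markers and features in $\overline T\setminus T$. By~\eqref{eq:value} and~\eqref{eq:unroll},
\begin{equation}\label{eq:loss}
\loss(T)\ \ge\ \miss+\beta d+\dev/J\ \ge\ 0 .
\end{equation}

We compare $\rho$ with $\rho^*=\rho'$. Call a unit a \emph{fork} if both routes visit it and they pick different cells. A fork is either not clean, or is clean and counted in $\dev$. So the forks have total weight at most $\dev+\unc$. At each level, the units of $\rho^*$ at or below a fork $X$ have total weight at most $w_X$. Hence, at each level, the two routes agree outside a weight of $\dev+\unc$.

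Now consider what the markers and features of $\overline T$ are worth to $t'$.
\begin{itemize}
\item Their base value is $r+2$.
\item The marker of $c_0$ is the hot root marker of $t'$, and adds $\Delta_0$.
\item The internal markers add at least $r\Delta(1-\dev-\unc-\fail)$.
\item There are at least $aN/s$ vertices $v\in I\cap V_i$. Each adds $sB/N$, unless the two routes reach different leaves for $v$, or $t'$ failed at that leaf, or $\omega_v\ne\omega(t)_v$. The last exception applies to at most $2d$ vertices. So the features add at least $Ba-sB(\dev+\unc+\fail)-2sBd/N$.
\end{itemize}
Every marker and feature is worth at most $3\Lambda$ times its base value. Passing from $\overline T$ to $T$ therefore removes at most $3\Lambda\cdot\miss$ of this amount. Since $r\Delta+sB\le\Lambda$ and $d/N=pD\beta d$,
\[
t'(T)\ \ge\ Y-\Lambda(\unc+\fail)-\Lambda\big(\dev+2pD\beta d+3\,\miss\big).
\]
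By~\eqref{eq:loss} and the definition of $C$, the last term subtracted is at most $C\cdot\loss(T)$.
\end{proof}

\begin{proposition}\label{prop:yes}
If $G$ is a yes-graph and $K$ is large, then $\OPT\le W-q/(4C)$. The bound holds even for IR mechanisms that violate each IC constraint by at most $r$.
\end{proposition}
\begin{proof}
Fix such a mechanism. Under the coupling, draw $T_t$ from the lottery for $t$, and let $z=\E[\loss(T_t)]\ge0$. Lemmas~\ref{lem:couple} and~\ref{lem:transfer} give
\[
\E[t'(T_t)]\ge Y-Cz-1-o(1),
\]
while~\eqref{eq:U} gives
\[
\E[t(T_t)]\le P+\frac1{8C}-z .
\]
Apply~\eqref{eq:ic}, weakened by $r$, and then~\eqref{eq:Y}. The expected utility of a marked type satisfies
\[
\E[u(t')]\ \ge\ 4r-4-Cz\ \ge\ 1-Cz .
\]
It is also nonnegative, by IR.

We add up the payments. A plain type pays at most $\Lambda+1$. A marked type pays at most $\Lambda+1+\Delta_0-u(t')$. Keyed types pay at most $P+1/(8C)-z$ on average. Every other type pays at most $5\Lambda$. So the revenue is at most
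\[
W+\frac q{8C}+10\Lambda q^2-\frac q2\Big(z+\max\{0,\,1-Cz\}\Big).
\]
The expression in parentheses is at least $1/C$, and $10\Lambda q^2=q/(8C)$. The revenue is therefore at most $W-q/(4C)$.
\end{proof}

\subsection{Completing the Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a small $\eps$, let $r=\lfloor\eps^{-1/15}\rfloor$, so that $\eps\le r^{-15}$. By Propositions~\ref{prop:no} and~\ref{prop:yes}, the last inequality of~\eqref{eq:params}, and $\Lambda/2\le W\le5\Lambda$, for large $K$ we have
\begin{equation}\label{eq:gap}
\OPT\ge(1-r^{-15})W\ \text{ for no-graphs},\qquad \OPT\le(1-4r^{-15})W\ \text{ for yes-graphs}.
\end{equation}
A $(1\pm\eps)$-approximation of $\OPT$ distinguishes the two cases.

Suppose one can be computed in time $2^{(\log m)^c}$ with $c=\eps^{-1/16}$. Then $c\le(r+1)^{15/16}$. By Lemmas~\ref{lem:graph} and~\ref{lem:dp}, $\log m=O(n^{1/(r+1)})$. So the problem of Theorem~\ref{thm:pcp} can be solved in time $2^{O(n^{\gamma})}$ with $\gamma=(r+1)^{-1/16}$. If this were possible for arbitrarily small $\eps$, that NP-hard problem would lie in SUBEXP. Since SUBEXP is closed under polynomial-time reductions, so would all of NP.
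\end{proof}

\begin{corollary}\label{cor:mech}
Assume that NP is not contained in the bounded-error randomized analogue of SUBEXP. For every sufficiently small constant $\eps$, no randomized algorithm can, within the time bound of Theorem~\ref{thm:main}, output with probability $2/3$ an IR mechanism that
\begin{itemize}
\item earns at least $(1-\eps)\OPT$ and violates IC by at most $\eps\OPT$;
\item can be run within the same time bound; and
\item charges between zero and the reported value of the best feasible set.
\end{itemize}
\end{corollary}
\begin{proof}
On our instances $\eps\OPT\le5\Lambda r^{-15}\le r$, so Proposition~\ref{prop:yes} applies to the mechanism. As in~\eqref{eq:gap}, its revenue is at least $(1-2r^{-15})W$ for no-graphs and at most $(1-4r^{-15})W$ for yes-graphs. Payments lie in $[0,5\Lambda]$, so $\mathrm{poly}(r)$ runs on sampled types distinguish the cases with probability $0.99$. The rest of the argument is unchanged.
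\end{proof}

\section{Submodular Valuations}\label{sec:submod}

Following~\cite{RW15}, a valuation distribution is \emph{over independent items} if each item has an independent random attribute, and the value of a set depends only on the attributes of its items. A \emph{value query} asks for a type's value for a set. A \emph{demand query} asks for a type's favorite set at given item prices, with ties broken by the oracle. Here a mechanism is a randomized procedure that receives a report, makes queries, and outputs a set and a payment. Queries made in preprocessing are counted. It must be IC and IR on every instance, in expectation over its coins.

\begin{proof}[Proof of Theorem~\ref{thm:submod}]
The items are $0,1,\dots,m$. Let $k=2\lfloor m/200\rfloor$, and let $R$ be a uniformly random $k$-subset of $[m]$. For $T\subseteq[m]$, define the scaled matroid rank functions
\[
f(T)=\tfrac1k\min\{|T|,\,k\},\qquad g(T)=\tfrac1k\min\big\{|T\setminus R|+\min\{|T\cap R|,\,k/2\},\ k\big\}.
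\]
Only item $0$ has a random attribute, which is $L$ or $H$ with equal probability. For $T\subseteq[m]$, let
\[
v_L(T)=v_H(T)=f(T)+g(T),\qquad v_L(T\cup\{0\})=2+f(T),\qquad v_H(T\cup\{0\})=\tfrac52+g(T).
\]
The marginal value of item $0$ is $2-g(T)$ or $\frac52-f(T)$. Both are nonnegative and nonincreasing in $T$, so both valuations are monotone submodular. Offering $R\cup\{0\}$ at price $3$ and all the items at price $7/2$ earns $13/4$.

Call a set \emph{revealing} if $f$ and $g$ differ on its intersection $T$ with $[m]$. This requires $|T\cap R|>k/2$ and $|T\setminus R|<k/2$, and hence $|T|<3k/2$. So a fixed set is revealing with probability at most $2^{3k/2}100^{-k/2}=2^{-\Omega(m)}$.

Define \emph{reference} valuations by replacing $g$ with $f$. They do not depend on $R$, they dominate the true valuations, and they agree with them on sets that are not revealing. So a reference demand set that is not revealing is also a true demand set, and we let the oracle return it.

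Run the mechanism on report $L$ with the reference valuations. The sets in its value queries, the answers to its demand queries, and its output are $2^{o(m)}$ sets independent of $R$. With probability $1-o(1)$ none is revealing, and then the true run is identical. So the set $T_L$ allocated to type $L$ is revealing with probability $o(1)$.

On a set that is not revealing, $2v_L-v_H$ equals $2f$ or $\frac32+f$, and so is at most $\frac52$. By~\eqref{eq:ic}, type $H$ has utility at least $\E[v_H(T_L)-v_L(T_L)]$. The revenue, averaged over $R$, is therefore at most
\[
\tfrac12\cdot\tfrac72+\tfrac12\,\E\big[2v_L(T_L)-v_H(T_L)\big]\ \le\ 3+o(1).
\]
For some $R$ it is at most $(12/13+o(1))\cdot13/4$.
\end{proof}

\section{Conclusions and Discussion}

When types are listed explicitly, near-optimal revenue maximization for additive bidders is no harder than welfare maximization. We have shown that this fails for product priors, already for one bidder with two possible values per item. In our instances the efficient allocation is easy to find for every type. What is hard is to determine how much one type gains by imitating another, when she has exponentially many reports to choose from and can select where her values are unusually high.

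Theorem~\ref{thm:main} relies on a constraint that ties many items to a single choice. It does not apply to independent values with no constraint, or with a unit-demand or matroid constraint. We prove no upper bound here, and we have not optimized the exponent $1/16$. It would be interesting to know whether the hardness persists when the maximal feasible sets are listed explicitly.

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
We may assume $\delta_0n\le k\le n$, since otherwise only one case is possible. Color $G_0$ properly with $s$ colors, greedily. Take $s$ disjoint copies of $G_0$, shift the colors cyclically from one copy to the next, and let the color classes be the sides. Each vertex of $G_0$ appears exactly once in each side. So every side has $n$ vertices, and the copies of an independent set $I_0$ of $G_0$ form an independent set with $|I_0|$ vertices in each side.

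Let $K$ be the least multiple of $s$ with $N=K^{r+1}\ge sn$. For large $n$ we have $N\le2sn$. Add $(N-sn)/s$ isolated vertices to each side, and identify the vertices with $[K]^{r+1}$ arbitrarily. Put $a=(sk+N-sn)/N$, which lies in $[\delta,1]$. If $\alpha(G_0)\ge k$, then $G$ is a yes-graph. If $\alpha(G_0)\le k-\delta_0n$, then $\alpha(G)\le aN-\delta_0sn\le(a-\delta)N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
There are $(A^2K)^\ell$ units at level $\ell$, and $A=2^{\Theta(K)}$. For fixed $r$, the numbers $J$ and $|\Sigma|$ are constants, and there are $O(K^{r+1})$ channel items. So $\log m=\Theta(K)$. Every value and probability is a rational number with $O(\log m)$ bits.

Now let each item be given a coefficient. Since $\cF$ is downward-closed, we may replace negative coefficients by zero and drop those items at the end. Fix a side $i$. As $V_i$ is independent, each channel belongs to at most one vertex of $V_i$. Define the \emph{worth} of each unit from the bottom up.
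\begin{itemize}
\item For a leaf with address $v\in V_i$, it is the maximum, over $\sigma\in\Sigma$, of the coefficient of feature $\sigma$ plus the coefficients of the items that $\sigma$ specifies on the channels of $v$. Other leaves have worth zero.
\item For any other unit, it is the maximum, over its cells, of the coefficient of the cell's marker, plus the largest coefficient of its keys, plus the total worth of its children.
\end{itemize}
A route visits exactly one leaf for each vertex, so no channel is counted twice. The best bundle for side $i$ therefore achieves the worth of the root, plus the larger of the two coefficients for each bit of each channel that belongs to no vertex of $V_i$. Take the best side, and compare the result with the filler together with the best root marker.
\end{proof}

\end{document}
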